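# The analytic Langlands correspondence for $PGL_2$ on curves of genus at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hecke operators of Etingof, Frenkel and Kazhdan for $PGL_2$ are compact on every curve of genus $g\ge2$ over a local field of characteristic zero. Over $\mathbb C$, without marked points, we determine their joint spectrum. It is simple, it is given by the opers with real monodromy, and every such oper occurs.

## 1. Introduction

Let $X$ be a smooth projective geometrically connected curve of genus $g\ge2$ over a local field $F$ of characteristic zero, with canonical bundle $K$. Let $\mathrm{Bun}$ be the stack of $PGL_2$-bundles on $X$, and $\mathrm{Bun}^\circ$ the variety of stable bundles without nontrivial automorphisms. Let $\mathcal H=\mathcal H^0\oplus\mathcal H^1$ be the space of square-integrable half-densities on $\mathrm{Bun}^\circ(F)$, split by parity of degree.

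The Hecke operator $H_x$ integrates a half-density over the modifications of a bundle at $x\in X(F)$. Following Langlands and Teschner [T], Etingof, Frenkel and Kazhdan made two conjectures [EFK1; EFK2, §1].

- **Compactness** [EFK2, Conjecture 1.2]. The $H_x$ extend to commuting compact self-adjoint operators on $\mathcal H$ with zero common kernel.
- **The correspondence.** For $F=\mathbb C$, their joint eigenvalues, up to sign, correspond bijectively to the opers with real monodromy.

### Previous results

On $\mathbb P^1$ with parabolic points, [EFK3] proves compactness and shows that the spectrum injects into the real opers, bijectively for four or five points. Klyuev [Kl] proved compactness in genus one over $\mathbb C$. Ambrosino and Teschner [AT] proved the bijection in genus zero for any number of points carrying nonzero principal series parameters.

For $g\ge2$ there are regularity results for Schwartz half-densities [BKP], and the real opers are known to be discrete [Fa, DW]. To my knowledge, even boundedness of $H_x$ was not known for any curve of genus $g\ge2$.

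### New results

**Theorem A.** *The $H_x$ extend to commuting compact self-adjoint operators on $\mathcal H$. The same holds with any finite set of parabolic points.*

Now let $F=\mathbb C$. An *oper* is an operator $\partial_z^2+t:K^{-1/2}\to K^{3/2}$. Opers form an affine space $\mathrm{Op}$ over $H^0(K^2)$. An oper is *real* if its monodromy is conjugate into $SL_2(\mathbb R)\cong SU(1,1)$. In a basis $y_1,y_2$ of solutions with Wronskian $1$ and monodromy in $SU(1,1)$, it defines two single-valued sections
$$\beta=\pm\left(|y_1|^2-|y_2|^2\right).\tag{1}$$
Let $\mathcal R$ be the set of all these sections, and let $t_\beta$ be the oper of $\beta$.

**Theorem B.** *Let $F=\mathbb C$, with no marked points. For a suitable normalization of Haar measure, $\mathcal H$ has an orthonormal basis $(e_\beta)_{\beta\in\mathcal R}$ with*
$$H_xe_\beta=\beta(x)e_\beta\qquad(x\in X).$$
*In particular, the common kernel is zero, the joint spectrum is simple, and every real oper occurs.*

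Thus both conjectures hold for $PGL_2$ on every compact Riemann surface of genus at least two.

### Method

Kirk [Ki] exhibits the traceless character variety of the six-punctured sphere as a double cover of the genus two moduli space $\mathbb{CP}^3$, branched over the Kummer surface. At the central representations the branch surface has nodes. A nondegenerate Hessian identifies the cover there with $\varepsilon^2=a^2+bc$, the cone on $S^2\times S^3$.

A similar picture appears here: we pass to a double cover branched along a nodal surface, and compute at its central points. Ordering the points of two Hecke modifications gives such a cover, with the same local model at the central modification $E(-x)\subset E$. The contribution of the node to $H_{x+\varepsilon}H_{x-\varepsilon}$ is a multiple of the identity at leading order, and a Hitchin Hamiltonian at the next order (§4). This produces the opers.

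Section 3 proves compactness. Sections 5 and 6 prove simplicity and surjectivity, using Drinfeld's Fourier transform on spaces of extensions [D]. Its relation to separation of variables is explained in [Fr].

## 2. Preliminaries

We represent $PGL_2$-bundles, étale locally on the base, by rank two bundles modulo line bundles. The canonical bundle of $\mathrm{Bun}$ is $\mathcal K=\det R\Gamma(\operatorname{ad}E)$. Half-densities are sections of $\|\mathcal K\|^{1/2}$, where $\|\cdot\|$ is the normalized absolute value, so $\|c\|=|c|^2$ over $\mathbb C$. They pull back to any family of bundles as sections of this line bundle.

Consider the stack of inclusions $E'\subset E$ of colength one at $x$. Its projections $p$ (to $E$) and $r$ (to $E'$) are $\mathbb P^1$-fibrations. Their relative canonical bundles satisfy $\omega_p\otimes\omega_r\cong K_x$ and $p^*\mathcal K\otimes\omega_p\cong r^*\mathcal K\otimes\omega_r$. Hence
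$$r^*\mathcal K\cong p^*\mathcal K\otimes\omega_p^2\otimes K_x^{-1}.\tag{2}$$
As in [EFK2], this defines
$$H_xf(E)=\int_{p^{-1}(E)(F)}r^*f,$$
with values in $\|K_x\|^{-1/2}$. We trivialize that line by a local coordinate. On nonnegative measurable half-densities, Tonelli's theorem shows that the $H_x$ are symmetric and commute.

Fix $x_0\in X(F)$. Let $M$ be the smooth projective variety of stable rank two bundles with determinant $\mathcal O(x_0)$. The odd stable locus of $\mathrm{Bun}$ is $[M/\Gamma]$, where $\Gamma=\operatorname{Pic}^0(X)[2]$ acts generically freely.

**Lemma 1.** *Over $\bar F$, any two $PGL_2$-bundles are joined by a chain of modifications at $x$. If $\det E\cong\det E'$, then some $E'(-nx)$ embeds in $E$ with cokernel supported at $x$.*

*Proof.* On the affine curve $X\setminus x$ we have $E\cong\mathcal O\oplus\det E$. Choose an isomorphism there and clear its poles at $x$. For the first assertion, first normalize the determinants to $\mathcal O$ or $\mathcal O(x)$. ∎

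**Lemma 2.** *Over $\mathbb C$, the set $\mathcal R$ consists exactly of the smooth real sections of $\|K\|^{-1/2}$ satisfying*
$$\beta\beta_{z\bar z}-\beta_z\beta_{\bar z}=-1.\tag{3}$$
*Moreover, $t_\beta=t_{\beta'}$ implies $\beta'=\pm\beta$.*

*Proof.* Differentiating (3) gives $\beta\beta_{zz\bar z}=\beta_{zz}\beta_{\bar z}$. Where $\beta=0$ we have $|\beta_z|=1$, so the zero set is a smooth curve on which $\beta_{zz}=0$. Thus $t=-\beta_{zz}/\beta$ is smooth, and the same identity shows that it is holomorphic.

Since $\beta$ is killed by $\partial_z^2+t$ and its conjugate, it is a monodromy-invariant Hermitian form in a basis of solutions with Wronskian $1$. The left side of (3) is the determinant of this form. This gives (1), and also the converse. The last assertion holds because the monodromy of an oper is irreducible. ∎

## 3. Proof of Theorem A

Let $\mathbf M$ be the disjoint union of the twists of $M$ by the finitely many classes in $H^1(F,\Gamma)$. Over $\mathbb C$ it is just $M$. The manifold $\mathbf M(F)$ is compact, and pullback embeds $\mathcal H^1$ in $L^2(\mathbf M(F))$, isometrically up to a constant. Fix a positive continuous $\Gamma(F)$-invariant half-density $\psi$ on $\mathbf M(F)$. It defines a half-density on the odd stable locus of $\mathrm{Bun}$.

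Let $p:C_n\to\mathbf M$ parametrize chains $E=E_0\supset\dots\supset E_{2n}$ of modifications at $x$. It is a tower of $\mathbb P^1$-fibrations, and its endpoint map to $\mathrm{Bun}$ is smooth. Where $E_{2n}$ is stable, put $r=E_{2n}(nx)\in\mathbf M$. This rule commutes with $\Gamma$, so it makes sense on the twists.

After division by $\psi$, the operator $H_x^2$ on $\mathcal H^1$ is the restriction of
$$Tu(E)=\int_{p^{-1}(E)(F)}u(r(w))\,k(w)\,dw .$$
Here $dw$ is a positive continuous density on the fibres of $C_1$. The weight $k$ is positive and continuous off the locus $\Sigma\subset C_1$ where $E_2$ is unstable. The operator $T$ is symmetric for the measure $\psi^2$.

At a point of $\Sigma$, the Harder–Narasimhan sequence is $0\to L\to E_2\to L''\to0$ with $\deg L=\deg L''+1$. This stratum is smooth of codimension $g$, with normal space $H^1(L^{-1}L'')$ [AB]. Let $s_1,\dots,s_g$ be local equations for $\Sigma$.

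**Lemma 3.** *Locally, $k\le C/\max_i\|s_i\|$.*

*Proof.* We use an elementary modification as in [Be]. Blow up $\Sigma$, and let $e$ be a local equation of the exceptional divisor. Replace the family $E_2$ by the kernel $\widetilde E$ of its map to $L''$ along that divisor. This construction commutes with tensoring by line bundles, so it descends to $PGL_2$-bundles over $F$. Transition matrices change by
$$\begin{pmatrix}a&b\\ec&d\end{pmatrix}\longmapsto\begin{pmatrix}a&eb\\c&d\end{pmatrix}.$$
On $e=0$, therefore, $\widetilde E$ is the extension of $L$ by $L''$ given by a nonzero normal vector. Such an extension is stable. So $\psi(\widetilde E)$ is continuous on the whole blowup.

The quotients of $\operatorname{ad}E_2$ and $\operatorname{ad}\widetilde E$ by their intersection are supported on $e=0$. On each copy of $X$ they are $L^{-1}L''$ and $LL''^{-1}$, with Euler characteristics $-g$ and $2-g$. Hence a generator of $\mathcal K(\widetilde E)$ is $e^{-2}$ times a generator of $\mathcal K(E_2)$.

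Thus $k$ is locally comparable to $\|e\|^{-1}$. Since $\|e\|$ is comparable to $\max\|s_i\|$ and the blowup is proper, the lemma follows. ∎

**Lemma 4.** *Each geometric fibre of $C_1\to\mathbf M$ meets $\Sigma$ in finitely many points. At each of them, some $s_i$ has nonzero differential along the fibre.*

*Proof.* Let $E$ be stable of degree one. A point of $\Sigma$ over $E$ comes from a degree zero subbundle $L\subset E$ with quotient $L'$, through $E_2=\ker(E\to L'|_{2x})$.

Fix one such $L$. Any other is isomorphic to some $L'(-y)$. The extension class of $E$ in $H^0(KL^{-1}L')^*$ is then a nonzero multiple of evaluation at $y$. This space has dimension $g\ge2$, so the class kills a nonzero section. That section vanishes at every such $y$, so there are finitely many $y$.

A degree zero line bundle embeds in $E$ in at most one way up to scale. Otherwise a nonzero combination of two embeddings would vanish somewhere, contradicting stability. This proves finiteness.

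The tangent space to the fibre is $H^0(L^{-1}L'|_{2x})$. Its map to the normal space $H^1(L^{-1}L'(-2x))$ is the coboundary. The kernel has dimension at most $h^0(L^{-1}L')\le1$, so the map is nonzero. ∎

### Boundedness

Near an $F$-point of $\Sigma$, Lemma 4 gives analytic coordinates $(m,a,b)$, where $m$ is a coordinate on $\mathbf M(F)$ and $a$ is one of the $s_i$. Some other equation $s$ is not identically zero on the $b$-axis. By Weierstrass preparation, $s$ is a unit times a monic polynomial in $b$, say of degree $l$. For $0<\eta<1/(2l)$, Lemma 3 gives
$$k^{1+\eta}\le C\|a\|^{-1+\eta}\|s\|^{-2\eta}.$$
Factoring the polynomial and applying Hölder's inequality bounds the $b$-integral of the last factor uniformly in $(m,a)$.

By compactness, $k$ is bounded in $L^{1+\eta}$ on all fibres, for some $\eta>0$. Vitali's convergence theorem now shows that $T$ preserves $C(\mathbf M(F))$. In particular $T1$ is bounded, so $T$ is bounded on $L^2$ by the Schur test.

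For $0\le f\in\mathcal H^1$ we have $\|H_xf\|_2^2=\langle H_x^2f,f\rangle$. Hence $H_x$ is bounded on $\mathcal H^1$, and by symmetry on $\mathcal H^0$. The $H_x$ are therefore bounded, self-adjoint and commuting. Including $x$ among the parameters $m$ shows that their norms are locally bounded in $x$.

### Compactness

The images of $(p,r):C_n\dashrightarrow M\times M$ form an increasing sequence of constructible sets. They cover $M\times M$ over the uncountable field $\bar F$, by Lemma 1. So one of them is all of $M\times M$. Fix such an $n$.

Let $C_n^\circ$ be the open set where every $E_{2i}$ is stable and $(p,r)$ is smooth. The geometric fibres of $p$ are irreducible. By generic smoothness, $C_n^\circ$ is dense in *every* such fibre. Its complement therefore has measure zero in every fibre.

Choose continuous compactly supported functions $0\le\rho_j\uparrow1$ on $C_n^\circ(F)$. Insert $\rho_j$ into the integral for $T^n$, and call the result $T_j$. Since $(p,r)$ is a submersion on the support, $T_j$ has a continuous kernel and is compact.

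The continuous functions $(T^n-T_j)1$ decrease to zero, and they do so uniformly by Dini's theorem. Also $(T^n-T_j)^*1\le T^n1$. The Schur test gives
$$\|T^n-T_j\|^2\le\|(T^n-T_j)1\|_\infty\,\|T^n1\|_\infty\longrightarrow0.$$
Thus $T^n$ is compact. By self-adjointness, so are $T$ and $H_x$.

### Parabolic points

Replace $\mathbf M$ by the bundle of flags at a finite set $S\not\ni x$. Modifications at $x$ identify the $L^2$ spaces of the flag fibres unitarily. So the bounds on $T$ and $T^n-T_j$ persist.

Lemma 1 holds with flags, because elementary automorphisms on $X\setminus x$ act transitively on the flags at $S$. Choose $n$ large enough for the flag bundle. Each $T_j$ has a continuous compactly supported density on a correspondence whose projections are submersions. Hence $T_j1$ and $T_j^*1$ are continuous. The truncation argument above, applied to $T_j$ in place of $T^n$, shows that $T_j$ is compact. This completes the proof of Theorem A. ∎

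*Remark.* For $F\ne\mathbb C$ and no marked points, the common kernel of the $H_x$, $x\in X(F)$, is nonzero. Indeed, small deformations of a constant conic without $F$-points have no $F$-rational modifications.

## 4. The double cover and its node

From now on $F=\mathbb C$. We first record a consequence of boundedness (compare [KP] in genus zero).

**Lemma 5.** *For any smooth map $Y\to\mathrm{Bun}$ from a variety, pullback is continuous from $\mathcal H$ to $L^1_{\rm loc}(Y)$.*

*Proof.* The assertion is local in the smooth topology. By Lemma 1, any bundle is the endpoint of a chain, say of length $m$, starting in a relatively compact open set $U\subset\mathrm{Bun}^\circ$. Chains of length $m$ starting in $U$ form a smooth chart at this bundle. On that chart, the integral of $|f|$ against a positive smooth density is $\int_UH_x^m|f|\le C\|f\|_2$. ∎

For $G\in C_c^\infty(\mathfrak{sl}_2(\mathbb C))$, put
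$$I_G(\varepsilon)=\int_{\det N=-\varepsilon^2}G(N)\,\|dN/d\det N\|,\qquad N=\begin{pmatrix}a&b\\c&-a\end{pmatrix}.$$
Let $\Box=\partial_a^2+4\partial_b\partial_c$. The following is the classical limit formula of Gelfand–Naimark and Harish-Chandra.

**Lemma 6.** *The function $I_G$ is smooth, $\partial_\varepsilon^2I_G=I_{\Box G}$, and $\partial_\varepsilon\partial_{\bar\varepsilon}I_G(0)=-c_0G(0)$ for a constant $c_0>0$.*

*Proof.* We may average $G$ over $SU(2)$. Then, up to a positive constant,
$$I_G(\varepsilon)=\int_{\mathbb C}G\begin{pmatrix}\varepsilon&b\\0&-\varepsilon\end{pmatrix}d^2b,$$
which is smooth. A smooth invariant of a compact group is a smooth function of the basic polynomial invariants [S]. Thus $G=\widetilde G(-\det N,\operatorname{tr}NN^*)$, and the integral equals
$$\pi\int_{2|\varepsilon|^2}^\infty\widetilde G(\varepsilon^2,s)\,ds.$$
Differentiating gives the last assertion. The middle assertion follows by integration by parts, since $\Box$ acts on functions of $\varepsilon$ as $\varepsilon^{-1}\partial_\varepsilon^2\varepsilon$. ∎

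Let $U$ be $M$ or the even part of $\mathrm{Bun}^\circ$. Its cotangent vectors are Higgs fields $\phi\in H^0(\operatorname{ad}E\otimes K)$. Fix a coordinate $z$ on a disc in $X$.

**Proposition 7.** *Let $f\in\mathcal H$, and let $u$ be a smooth compactly supported half-density on $U$. Then*
$$B(x_1,x_2)=\int_Uu\,H_{x_1}H_{x_2}f$$
*is smooth on $X\times X$. At $\varepsilon=0$,*
$$\partial_\varepsilon\partial_{\bar\varepsilon}B(x+\varepsilon,x-\varepsilon)=-\kappa\int_Uuf,\qquad
\partial_\varepsilon^3\partial_{\bar\varepsilon}B(x+\varepsilon,x-\varepsilon)=-\kappa\int_Uu\,P_xf.\tag{4}$$
*Here $\kappa>0$ depends only on $U$. The operator $P_x$ is a holomorphic differential operator of order two on $\mathcal K^{1/2}|_U$, acting on $f$ distributionally. It equals its formal transpose, and its symbol is a nonzero constant times $\det\phi(x)$.*

*Proof.* Let $\mathcal Q$ classify inclusions $E''\subset E$ of colength two. Its projections $p,r$ to $\mathrm{Bun}$ are smooth and proper. Let $\delta:\mathcal Q\to X^{(2)}$ record the divisor.

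Call the points $E''=E(-y)$ *central*. Elsewhere $E/E''$ is cyclic and $(p,\delta)$ is smooth. By duality $(r,\delta)$ is smooth there too.

Near a central point, a frame of $E$ gives coordinates $(y,N)\in\mathbb C\times\mathfrak{sl}_2$ on the fibre of $p$, through
$$E''=(z-y-N)E.$$
The divisor is $\{y+\varepsilon,y-\varepsilon\}$, where $\varepsilon^2=-\det N$. So the double cover $\mathcal Q\times_{X^{(2)}}X^2$ has Kirk's local model $\varepsilon^2=a^2+bc$, times a smooth factor.

Away from the central locus, this cover is the stack of two successive modifications. Applying (2) twice gives
$$r^*\mathcal K\cong p^*\mathcal K\otimes\omega^2\otimes K_{x_1}^{-1}K_{x_2}^{-1},\qquad \omega=\omega_{\mathcal Q/\mathrm{Bun}}\otimes\delta^*K_{X^{(2)}}^{-1}.$$
This isomorphism does not depend on the order of the points, so it descends to $\mathcal Q$. It extends as an isomorphism across the central locus, which has codimension three.

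In our chart $\omega$ is generated by $dN/d\det N$, and the isomorphism is a holomorphic unit $h(E,y,N)$. At $N=0$, the tensor $(dN/d\det N)^2\,dz^{-2}$ is independent of the frame and coordinate, because to first order $N\in\operatorname{ad}E_y\otimes T_yX$. Thus $h(E,y,0)$ is a global unit on $\mathrm{Bun}\times X$. It is constant on each component, since $X$ and the chain varieties in Lemma 1 are proper and connected.

Now split the integral $B$ by a partition of unity. On a piece away from the central locus, $(r,\delta)$ is smooth. In a chart of $\mathrm{Bun}$, that piece pairs $f$ with a test density depending smoothly on the divisor. By Lemma 5 it is a smooth function on $X^{(2)}$. Near the diagonal it is a smooth function of $(y,\varepsilon^2)$, so it contributes nothing to (4).

For the central piece we may assume that $u$ has small support. This piece is $I_{G_y}(\varepsilon)$, where
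$$G_y(N)=\rho(N)\int u(E)\,f(E'')\,|h(E,y,N)|\,dE$$
and $\rho$ is a cutoff equal to $1$ near $0$. For small $N$, the map $E\mapsto E''$ is a local biholomorphism of $U$, equal to the identity at $N=0$. Changing variables shows that $G_y(N)$ is smooth in $(y,N)$.

Lemma 6 now gives smoothness and (4), with
$$P_xf=h^{-1/2}\,\Box_N\big(h^{1/2}f(E'')\big)\big|_{y=x,\,N=0}.$$
The derivative of $E''$ in the direction $N$ pairs with $\phi$ as $\pm\operatorname{tr}(N\phi(x))$, which gives the symbol. Formula (4) shows that these local operators glue. They are formally symmetric because $H_{x_1}H_{x_2}$ is symmetric. ∎

Normalize Haar measure so that $\kappa=2$ for $U=M$.

**Corollary 8.** *The space $\mathcal H$ has an orthonormal basis of joint eigenvectors. Every joint eigenvector $f=f^0+f^1$ has $f^1\ne0$. Its eigenvalue $\beta$ lies in $\mathcal R$, and on $M$*
$$P_xf^1=-4t_\beta(x)f^1.\tag{5}$$

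*Proof.* By (4), the common kernel is zero. Theorem A and the spectral theorem give the basis. Since $H_x$ reverses parity and $\beta\not\equiv0$, we have $f^1\ne0$.

For an eigenvector, $B=\beta(x_1)\beta(x_2)\int uf$. Hence $\beta$ is smooth, and the first identity in (4) is (3). So $\beta\in\mathcal R$ by Lemma 2.

Expanding (1) gives, near the diagonal,
$$\beta(x_1)\beta(x_2)=(\text{a smooth function on }X^{(2)})-\tfrac12\left|y_1(x_1)y_2(x_2)-y_2(x_1)y_1(x_2)\right|^2.\tag{6}$$
At $(x+\varepsilon,x-\varepsilon)$, the expression inside the bars is $\pm\left(2\varepsilon-\frac43t_\beta(x)\varepsilon^3+\cdots\right)$. The second identity in (4) now gives (5). ∎

Call $\beta\in\mathcal R$ and its oper *spectral* if $\beta$ is a joint eigenvalue. If $\beta$ is spectral, so is $-\beta$, with eigenvector $f^0-f^1$.

**Corollary 9.** *The spectral opers are Zariski dense in $\mathrm{Op}$.*

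*Proof.* Choose $x_1,\dots,x_{3g-3}$ in the disc so that the $t(x_i)$ are coordinates on $\mathrm{Op}$. Suppose a nonzero polynomial in them vanishes on all spectral opers. Substitute $-P_{x_i}/4$ for $t(x_i)$, in any order. By Corollary 8, the resulting operator kills a dense subspace of $\mathcal H^1$, so it is zero. But its principal symbol is nonzero, because the Hitchin map $\det:T^*M\to H^0(K^2)$ is dominant [Hi]. ∎

## 5. The Fourier transform of an eigenvector

Let $d>2g-2$ and $n=d+2g-2$. For $A\in\operatorname{Pic}^d(X)$, put
$$V_A=H^1(A^{-1}),\qquad V_A^*=H^0(KA).$$
A vector $v\in V_A$ defines an extension $0\to\mathcal O\to E_v\to A\to0$. The $V_A$ form a vector bundle $\mathcal V_d$ of rank $d+g-1$. The map $\mathcal V_d\to\mathrm{Bun}$ is smooth, since $H^1(A)=0$.

We suppress fixed one-dimensional factors. On $V_A$, the bundle $\mathcal K$ is the constant line
$$\lambda_A=\det R\Gamma(A)\otimes\det R\Gamma(A^{-1}).$$
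Scalars on $A$ act on $V_A$ with weight $-1$ and on $\lambda_A$ with weight $2d$. So $f\in\mathcal H$ pulls back to functions $f_A$ with
$$f_A(cv)=|c|^{-2d}f_A(v).$$
By Lemma 5 this pullback is locally integrable on $\mathcal V_d$. By homogeneity it is tempered along the fibres.

Let $\hat f$ be its fibrewise Fourier transform, with kernel $e^{-i\operatorname{Re}\langle v,q\rangle}$. It takes values in $\|\mu_A\|^{1/2}$, where
$$\mu_A=\lambda_A\otimes(\det V_A)^2=\det R\Gamma(A)\otimes\det R\Gamma(KA)^{-1}.$$
A nonzero $q\in V_A^*$ with divisor $D=\sum x_i$ gives exact sequences
$$0\to K^{-1}\to A\to A|_D\to0,\qquad 0\to\mathcal O\to KA\to KA|_D\to0.$$
These identify $\mu_A$ with $\operatorname{Nm}_D(K)^{-1}=\bigotimes K_{x_i}^{-1}$. The construction is equivariant for scalars. Off the zero section, $\hat f$ is therefore a distributional section of $\|\operatorname{Nm}K\|^{-1/2}$ on $X^{(n)}$.

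Every $\beta\in\mathcal R$ defines a continuous section of the same bundle:
$$\Phi_\beta(D)=\prod_i\beta(x_i).$$
As a function on $V_A^*$ it satisfies $\Phi_\beta(cq)=|c|^{2-2g}\Phi_\beta(q)$, so it is locally integrable. Let $\Psi_\beta$ be its inverse Fourier transform. This is a real distribution, with the same homogeneity as $f_A$, depending continuously on $A$.

**Proposition 10.** *If $f$ has eigenvalue $\beta$, its pullback to $\mathcal V_d$ is a constant multiple of $\Psi_\beta$. Consequently the joint spectrum is simple.*

*Proof.* The surjection $\pi:V_{A(x)}\to V_A$ pulls extensions back along $A\subset A(x)$. Its fibre over $v$ is the affine line of those upper modifications of $E_v$ at $x$ in which $\mathcal O$ stays saturated. This is the Hecke line minus one point. On $V_{A(x)}$ the isomorphism (2) is a polynomial unit, hence constant. Therefore $(H_xf)_A$ is the integral of $f_{A(x)}$ along $\pi$ against Haar measure.

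Iterate this over a reduced divisor $D'$ of degree $n$. For any Schwartz function $\eta$ on $V_A$, and almost all $(A,D')$, we obtain
$$\int_{V_{A(D')}}f_{A(D')}\,(\eta\circ\pi)=\Phi_\beta(D')\int_{V_A}f_A\,\eta.$$
Take $\eta$ to be the Fourier transform of a test function in $(A,q,D')$, and integrate over $(A,D')$. Fubini's theorem applies, by homogeneity and Lemma 5 applied to $\left(\prod_{x\in D'}H_x\right)|f|$.

The transpose of $\pi$ adds $D'$ to the divisor of $q$. Addition $X^{(n)}\times X^{(n)}\to X^{(2n)}$ is a local isomorphism at disjoint pairs. On that open set we have thus proved the distributional identity
$$\hat f(D+D')=c_1\,\hat f(D)\,\Phi_\beta(D').$$
The factor $c_1>0$ compares two algebraic identifications of line bundles on the projective variety $X^{(n)}\times X^n$, so it is constant.

The left side is symmetric in $D$ and $D'$; a similar symmetry is used in [AT]. Hence
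$$\hat f(D)\Phi_\beta(D')=\Phi_\beta(D)\hat f(D').$$
Every $D$ is disjoint from some $D'$ with $\Phi_\beta(D')\ne0$. So $\hat f=c\,\Phi_\beta$ on all of $X^{(n)}$, for a constant $c$.

The transform of $f-c\Psi_\beta$ is then supported on the zero section, so $f-c\Psi_\beta$ is polynomial on the fibres. Its degree is negative, so it vanishes.

Finally take $d$ odd. If $c=0$ then $f^1=0$, and so $f=0$ by Corollary 8. Thus $f\mapsto c$ is injective on each eigenspace. ∎

## 6. Every real oper occurs

Fix $d=4g+1$. Choose a nonempty affine open subset of $\operatorname{Pic}^d(X)$ over which $V_A$ and $\lambda_A$ are trivial. Let $J$ be its preimage under the étale map $L\mapsto A=L^{-2}(x_0)$. Write $\mathcal V=J\times V$ for the pullback of $\mathcal V_d$. On its stable locus define
$$\varpi:\mathcal V^s\to M,\qquad (L,v)\mapsto L\otimes E_v.$$

For $E\in M$, stability gives $H^1(L^{-1}E(-2y))=0$ for all $y$. So the sections of $L^{-1}E$ generate its first jets. For fixed $L$, the quotient $V^s/\mathbb C^*$ is the open set of nowhere vanishing maps in the projective bundle over $M$ with fibres $\mathbb P\operatorname{Hom}(L,E)$. Hence $\varpi$, and its restriction for each fixed $L$, are smooth and surjective with connected fibres.

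We will show that, for every $\beta\in\mathcal R$, the distribution $\Psi_\beta$ descends to a nonzero element of $\mathcal H^1$.

### Descent

**Lemma 11.** *Let $Q_t$ be an algebraic differential operator on a Zariski open subset of $\mathcal V$, depending polynomially on $t\in\mathrm{Op}$. If $Q_{t_\beta}\Psi_\beta=0$ for every spectral $\beta$, then the same holds for every $\beta\in\mathcal R$.*

*Proof.* We may assume that the open set is $\{\theta\ne0\}$ for a regular function $\theta$. For spectral $\beta$, the distribution $\Psi_\beta$ is locally integrable, by Proposition 10. After multiplication by a fixed high power of $\theta$, the operator $Q_t$ is therefore regular on $\mathcal V$, and the hypothesis holds on all of $\mathcal V$. Let $\hat Q_t$ be its fibrewise Fourier transform, again an algebraic differential operator.

*Simple zeros.* Where $q$ has simple zeros, these zeros and a scale parameter are local coordinates on $\mathcal V^*$. By (1),
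$$\Phi_\beta=\sum_{\mathbf a\in\{1,2\}^n}\pm|Y_{\mathbf a}|^2,\qquad Y_{\mathbf a}=e\prod_iy_{a_i}(x_i),$$
where $e$ is a holomorphic unit independent of $\beta$. The $Y_{\mathbf a}$ are linearly independent. So $\hat Q_t\Phi_\beta=0$ if and only if $\hat Q_tY_{\mathbf a}=0$ for all $\mathbf a$.

Using $y''=-ty$, write
$$\hat Q_tY_{\mathbf a}=\sum_{\mathbf b\in\{0,1\}^n}c_{\mathbf b}(t)\prod_iy_{a_i}^{(b_i)}(x_i).$$
The functions $c_{\mathbf b}(t)$ are independent of $\mathbf a$ and polynomial in $t$. The Wronskian matrices are invertible, so all $c_{\mathbf b}(t)$ vanish for spectral $t$. By Corollary 9 they vanish for all $t$.

*Multiple zeros.* Near any $q\ne0$, pass to the smooth finite cover that orders the zeros. The $Y_{\mathbf a}$ are holomorphic on it. Let $\Delta$ be the local discriminant. For $\operatorname{Re}s\gg0$, the previous step gives
$$\hat Q_t\big(|\Delta|^{2s}\Phi_\beta\big)=s\,|\Delta|^{2s}\Delta^{-m}\sum_{\mathbf a}Y'_{\mathbf a}(s)\,\overline{Y_{\mathbf a}}$$
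for some $m$. Here $Y'_{\mathbf a}(s)$ is holomorphic on the cover and polynomial in $s$.

Pair this with a test form, computing the right side on the cover. The distribution $|\Delta|^{2s}\Delta^{-m}$ continues meromorphically in $s$ and is regular at $s=0$. Indeed, resolution of singularities reduces this standard fact to monomials, where it follows by integration by parts. Letting $s\to0$ gives $\hat Q_t\Phi_\beta=0$ near $q$.

*The zero section.* It follows that $Q_t\Psi_\beta$ is polynomial in $v,\bar v$. The antiholomorphic Euler operator commutes with $Q_t$, so it acts on this polynomial by $-d$. Hence the polynomial is zero. ∎

Apply Lemma 11 to the vertical vector fields of $\varpi$, acting on $\varpi^*\mathcal K^{1/2}$. They kill $\Psi_\beta$, and so do their conjugates, because $\Psi_\beta$ is real. Since the fibres are connected,
$$\Psi_\beta|_{\mathcal V^s}=\varpi^*f_\beta$$
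for a distributional half-density $f_\beta$ on $M$. It is $\Gamma$-invariant, because $\Psi_\beta$ depends on $L$ only through $A$. By continuity, the equality holds for each fixed $L$.

The operator $P_x$ is algebraic on $M$ by GAGA, and it lifts Zariski locally along $\varpi$. Apply Lemma 11 to a lift of $P_x+4t(x)$. By (5) we obtain
$$P_xf_\beta=-4t_\beta(x)f_\beta\qquad\text{for every }\beta\in\mathcal R.\tag{7}$$

### Regularity

Write $W^s$ for the $L^2$ Sobolev space of order $s$. We need a Sobolev form of [Hö, Theorem 8.1.8].

**Lemma 12.** *Let $\Phi$ be a distribution on $\mathbb R^m$, homogeneous of degree $-a$, with inverse Fourier transform $\Psi$. Let $v,q\ne0$. Then $\Psi$ is microlocally $W^s$ at $(v,q)$ if and only if $\Phi$ is microlocally $W^{s-a+m/2}$ at $(q,-v)$.*

*Proof.* Take cutoffs $\rho$ near $v$ and $\chi$ near $q$. The first condition means that, for sufficiently small supports,
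$$\int_0^1h^{-2s}\|\chi(hD)\rho\Psi\|_2^2\,\frac{dh}h<\infty,\qquad D=-i\partial.$$
The order of the two cutoffs is immaterial in this criterion. Plancherel's theorem and the substitution $q\mapsto q/h$ give
$$\|\chi(hD)\rho\Psi\|_2=C\,h^{a-m/2}\|\chi\,\rho(-hD)\Phi\|_2,$$
and the lemma follows. ∎

In our case $a=2g-2$ and $m/2=d+g-1$, so the shift in order is $d-g+1$.

**Proposition 13.** *For every $\beta\in\mathcal R$, we have $f_\beta\ne0$ and $f_\beta\in W^s(M)$ for all $s<g$.*

*Proof.* Fix $L\in J$ and a nonzero covector $\phi$ at $E\in M$. Let $Z$ be the zero divisor of $\phi$. Stability gives $\deg Z\le2g-2$.

Choose a generic embedding $\iota:L\to E$, with extension class $v$. The pullback of $\phi$ to $V_A$ is the covector
$$q=\iota\wedge\phi\iota\in H^0(KA).$$
Microlocal regularity is preserved and detected by pullback along a submersion. By Lemma 12, it suffices to study $\Phi_\beta$ at $(q,-v)$.

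The eigenlines of $\phi$, with its zeros divided out, form a curve in $\mathbb P(E)$ containing no fibre. This curve is reduced if $\det\phi\ne0$, and it is twice a section otherwise. Since sections generate first jets, a generic $\iota$ meets the reduced curve transversally and misses it over $Z$. Hence
$$\operatorname{div}q=\begin{cases}Z+R,&\det\phi\ne0,\\Z+2R,&\det\phi=0,\end{cases}$$
with $R$ reduced and disjoint from $Z$.

We use two facts about an effective divisor $Y$ of degree less than $d$.

1. The restriction $H^0(KA)\to H^0(KA|_Y)$ is onto.
2. The functional $v$ factors through it exactly when $(E/L)(-Y)$ lifts to $E$. By stability this forces $\deg Y>d/2$.

Let $\zeta$ denote the elementary symmetric functions of the clusters of zeros near $Z$. By the first fact they are part of a coordinate system at $q$. Their differentials span the functionals that factor through $H^0(KA|_Z)$. These zeros contribute a continuous factor $\Phi_Z(\zeta)$ to $\Phi_\beta$.

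*Case $\det\phi\ne0$.* Near $q$, the function $\Phi_\beta$ is $\Phi_Z(\zeta)$ times a smooth function. Since $\deg Z<d/2$, the covector $v$ is not in the span of the $d\zeta$. So $\Phi_\beta$ is microlocally smooth at $(q,-v)$.

*Case $\det\phi=0$.* Write $R=x_1+\dots+x_\nu$, and let $L_0=\ker\phi$. Then $L_0\cong(E/L)(-R)$. The second fact gives
$$2\nu\ge d+1,\qquad v=\sum_ic_i\operatorname{ev}_{x_i}.$$
Also $\deg(Z+R)\le(d+4g-4)/2<d$.

Every $c_i$ is nonzero. Otherwise $L_0(x_i)$ would also lift to $E$. Since $\deg L_0-\deg L=d-\nu>0$, we have $\operatorname{Hom}(L_0,L)=0$. That lift would therefore extend the inclusion of $L_0$, contradicting its saturation.

Let $\Delta_i$ be the squared difference of the two zeros near $x_i$. Its differential at $q$ is a nonzero multiple of $\operatorname{ev}_{x_i}$. By the first fact, $(\zeta,\Delta_1,\dots,\Delta_\nu)$ is part of a coordinate system. Formula (6) gives
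$$\Phi_\beta=\Phi_Z(\zeta)\sum_{I\subset\{1,\dots,\nu\}}a_I\prod_{i\in I}|\Delta_i|,$$
with smooth coefficients $a_I$. The coefficient of the full product is nonzero at $q$.

A term omitting an index $j$ is a smooth multiple of a function independent of $\Delta_j$. It is microlocally smooth at $(q,-v)$, since $c_j\ne0$.

On $\mathbb C$, the Fourier transform of a cutoff of $|\Delta|$ is asymptotic to a nonzero multiple of $|\xi|^{-3}$. So $|\Delta|$ is locally $W^\sigma$ for $\sigma<2$. In a small cone about $-v$, each frequency dual to a $\Delta_i$ is comparable to the total frequency. The full product is therefore microlocally $W^\sigma$ for $\sigma<2\nu$. Lemma 12 gives regularity of $f_\beta$ at $(E,\phi)$ of every order
$$s<2\nu-(d-g+1),$$
and this bound is at least $g$. The two cases together prove that $f_\beta\in W^s(M)$ for $s<g$.

*Nonvanishing.* In the second case the full product is not microlocally smooth. To see this, take arbitrarily small product cutoffs whose factor in the variables other than the $\Delta_i$ has nonzero integral against $\Phi_Z$. The Fourier transform along the ray through $-v$ then decays exactly like $|\xi|^{-3\nu}$. By Lemma 12, $f_\beta$ is singular at every nonzero nilpotent Higgs field.

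Such a field exists. Take a nonsplit extension $0\to\mathcal O\to E\to\mathcal O(x_0)\to0$, which is stable, and a nonzero map $\mathcal O(x_0)\to K$. Hence $f_\beta\ne0$. ∎

### Proof of Theorem B

By Corollary 8 and Proposition 10, it remains to show that every $\beta\in\mathcal R$ is spectral.

By Proposition 13, $f_\beta$ is a nonzero element of $\mathcal H^1$. The odd parts of the eigenvectors are multiples of the $f_{\beta'}$ with $\beta'$ spectral, and they span a dense subspace of $\mathcal H^1$. So
$$\int_Mf_\beta f_{\beta'}\ne0$$
for some spectral $\beta'$.

Since $g\ge2$, both half-densities lie in $W^1(M)$. The operator $P_x$ is formally symmetric of order two on the compact manifold $M$, so its symmetry extends to $W^1(M)\times W^1(M)$. By (7),
$$\big(t_\beta(x)-t_{\beta'}(x)\big)\int_Mf_\beta f_{\beta'}=0$$
for all $x$ in the disc. Thus $t_\beta=t_{\beta'}$, and Lemma 2 gives $\beta=\pm\beta'$. Both signs are spectral. ∎
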